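\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\diag}{\mathrm{diag}}\newcommand{\ord}{\mathrm{ord}}\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Drig}{D_{\mathrm{rig}}}\newcommand{\Dcr}{D_{\mathrm{cris}}}\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\RN}{\mathrm N}\newcommand{\fr}{\mathfrak r}
\newtheorem*{main}{Main Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Vanishing Hecke $L$-values and twisted Fermat Jacobians}
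\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $p$ be a prime, $K$ a CM field and $F$ its maximal totally real subfield. Let $\chi$ be a \emph{self-dual} Hecke character of $K$: it is unitary, and its restriction to $\A_F^\times$ is the quadratic character of $K/F$. Then $\chi|\cdot|^{1/2}$ is algebraic. Fix an isomorphism $\C\simeq\overline\Q_p$, and let $\psi:G_K\to E^\times$ be the $p$-adic avatar of $\chi|\cdot|^{1/2}$, where $E/\Q_p$ is a large finite extension. The Bloch--Kato conjecture predicts that $\dim H^1_f(K,\psi)$ is the order of vanishing of $L(s,\chi)$ at $s=\frac12$. We prove the following part of it.

\begin{main}
Assume that Leopoldt's conjecture holds for $F$ and $p$. (By Brumer's theorem \cite{Br}, it holds for every $p$ when $F$ is abelian over $\Q$.) Then
$$L(\tfrac12,\chi)=0\quad\Longrightarrow\quad H^1_f(K,\psi)\neq0 .$$
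\end{main}

\begin{rem}
There is no other hypothesis. The primes above $p$ may be split, inert or ramified, and $p$ may be $2$. The conductor, infinity type and root number of $\chi$ are arbitrary.
\end{rem}

Our motivation is the work of Diaconu and Tian \cite{DT} on the twisted Fermat curves $X^r+Y^r=\delta$, for an odd prime $r$. They study the Jacobian $J_\delta$ of the quotient $y^2=x^r+\delta^2/4$ over a totally real field of odd degree containing $\Q(\mu_r)^+$. They prove that its Mordell--Weil group is finite when $L(1,J_\delta)\ne0$, and that $L(1,J_\delta)\neq 0$ for infinitely many classes $\delta$. Their double Dirichlet series are not available over $\Q$, where the $L$-function has degree $r-1$. The Main Theorem allows one to prove nonvanishing by descent instead. In the next two statements, which are unconditional, $k$ is a real abelian number field, for instance $\Q$, and $\delta\in k^\times$.

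\begin{cor}\label{corA}
Let $A$ be the Jacobian of $X^r+Y^r=\delta$, of one of its quotients $y^r=x^a(\delta-x)^b$ with $r\nmid ab(a+b)$, or of $y^2=x^r+\delta$. If $\Sel_{p^\infty}(A/k)$ is finite for a single prime $p$, then $L(1,A/k)\neq0$.
\end{cor}

The case $p=2$, together with Smith's work \cite{Sm}, gives the even parity case of Goldfeld's conjecture for Jacobians of arbitrarily large dimension.

\begin{cor}\label{corB}
Suppose that $r$ is unramified in $k$, and that $\delta$ is not an $r$-th power in some completion of $k$ above $r$. Let $J$ be the Jacobian of $y^2=x^r+\delta$. Then $L(1,J^\xi/k)\neq0$ for exactly half of the quadratic twists $J^\xi$, and for $100\%$ of those with root number $+1$.
\end{cor}

The ordering of the twists is given in \S4.2. For $k=\Q$ one may order the curves $dy^2=x^r+\delta$ by $|d|$, with $d$ square-free.

For $F=\Q$ the Main Theorem is due to Rubin \cite{Ru} and, at the remaining primes, to Burungale and Tian \cite{BT}. These proofs use elliptic units, for which no substitute is known when $F\neq\Q$. Converse theorems at every prime have recently been announced for all elliptic curves over $\Q$ \cite{OA}; see also \cite{BT2}. For $F\ne\Q$, the known results come from Hsieh's Eisenstein congruences \cite{Hs}, completed by Burungale, He, Tian and Ye \cite{BHTY}. They require, among other things, an ordinary CM type at $p$ and $p\nmid 6h_K^-\,\mathrm{disc}(F)$. For Fermat Jacobians over $\Q$ this excludes both $p=2$ and $p=r$, the primes at which descent can be carried out in twist families. When the root number is $-1$, many cases also follow from Nekov\'a\v r's parity theorems \cite{Ne2}.

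We use the method of Bella\"iche and Chenevier \cite{BC1}, who deform a nontempered automorphic form on $U(3)$; see also Skinner and Urban \cite{SU}. Hernandez \cite{He} adapted it to holomorphic forms on $U(2,1)$. The method produces a class either in $H^1_f(K,\psi)$ or in $H^1_f(K,E(1))=\cO_K^\times\otimes E$. The second group vanishes only when $F=\Q$, and this is the obstacle to treating other CM fields pointed out in the introduction of \cite{He}. Our new observation is that the holomorphic form has a non-dominant weight, and that this forces half of the $p$-adic logarithms of the unwanted unit to vanish.

Fix a prime $v_0\nmid p$ of $F$ that is inert in $K$, and let $\Sigma$ be the CM type of $\chi$. In \S2 we define \emph{admissible families}, which are certain deformations of $1\oplus\psi\oplus E(1)$. The proof has two parts.

\begin{enumerate}
\item An admissible family yields either a nonzero element of $H^1_f(K,\psi)$, or a nonzero $u\in\cO_K[1/v_0]^\times\otimes E$ such that $\log_p\tau(u)=0$ for all embeddings $\tau\notin\Sigma$ (Theorem \ref{arith}).

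\quad This uses Ribet's lattice argument \cite{Ri} and Kisin's continuation of crystalline periods \cite{Ki}, in the form given by Kedlaya, Pottharst and Xiao \cite{KPX}.

\item If $L(\frac12,\chi)=0$, then an admissible family exists (Theorem \ref{anal}).

\quad This uses Rogawski's description of the discrete spectrum of $U(3)$, and the families of overconvergent cusp forms of Boxer and Pilloni \cite{BP}, which exist at every prime.
\end{enumerate}

\subsection{Deduction of the Main Theorem from (1) and (2)}
It is enough to show that an element $u$ as in (1) is zero. Since $K$ is CM and $v_0$ is inert, we have $\cO_K[1/v_0]^\times\otimes E=\cO_F[1/v_0]^\times\otimes E$. Every embedding of $F$ extends to an embedding of $K$ outside $\Sigma$. Hence $\log_p\tau(u)=0$ for \emph{all} $\tau:F\hookrightarrow E$. Summing over $\tau$ gives
$$0=\log_p\RN_{F/\Q}(u)=\ord_{v_0}(u)\cdot\log_p\RN v_0 ,$$
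and so $u\in\cO_F^\times\otimes E$. Leopoldt's conjecture says that the $p$-adic logarithms are jointly injective on this space. Thus $u=0$. \qed

\begin{rem}
Leopoldt's conjecture enters only in this last step; I have not been able to remove it when $F$ is not abelian. Also, Corollary \ref{corA} reduces the nonvanishing of $L(1,J_\delta/\Q)$ for infinitely many $\delta$ to a question about Selmer groups, but that question is not settled here. The twists treated in Corollary \ref{corB} are quadratic.
\end{rem}

\section{Arithmetic methods}

\emph{Notation.} Uniformizers correspond to geometric Frobenius elements. The cyclotomic character $\epsilon$ then corresponds to $|\cdot|$, and we give it Hodge--Tate weight $1$. We identify the embeddings of $K$ into $\C$ and into $E$. For $w\mid p$, let $I_w$ be the set of embeddings inducing $w$.

At the infinite place defined by $\sigma$, the character $\chi$ is $x\mapsto(\sigma x/|\sigma x|)^{m_\sigma}$, where $m_\sigma$ is odd and $m_{\bar\sigma}=-m_\sigma$. Put $\Sigma=\{\sigma: m_\sigma>0\}$. We have $\psi\psi^c=\epsilon$, and for $w\mid p$,
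\begin{equation}\label{psi}
\psi|_{K_w^\times}=\chi_w|\cdot|_w^{1/2}\prod_{\tau\in I_w}\tau^{(1+m_\tau)/2}.
\end{equation}
For a continuous character $\eta$ of $K_w^\times$, let $\cR(\eta)$ be the associated rank one $(\varphi,\Gamma)$-module over the Robba ring \cite[\S6.2]{KPX}.

An \emph{admissible family} consists of the following data, for some finite enlargement of $E$:
\begin{itemize}
\item a smooth connected affinoid curve $Y$ over $E$, and a point $y_0\in Y(E)$;
\item a continuous representation $V=V'\oplus V''$ of $G_K$ on a finite projective $\cO(Y)$-module, unramified outside a finite set ($V''$ may be zero);
\item continuous characters $\eta_w:K_w^\times\to\cO(Y)^\times$, for $w\mid p$.
\end{itemize}
They are required to satisfy three conditions.
\begin{enumerate}
\item[(A)] The semisimplification of $V_{y_0}$ is $1\oplus\psi\oplus\epsilon$, and $1$ occurs in $V'_{y_0}$. The generic fibre of $V'$ is absolutely irreducible of dimension at least $2$.
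\item[(B)] At every finite place $w\nmid pv_0$, inertia acts on $V$ through a finite quotient.
\item[(C)] For each $w\mid p$ and infinitely many $y\in Y$, there is a nonzero map $\cR(\eta_w(y))\to\Drig(V_y|_{G_{K_w}})$. Moreover,
$$\eta_w(y_0)=\prod_{\sigma\in\Sigma\cap I_w}\sigma^{e_\sigma}\qquad\text{with integers } e_\sigma\geq0 .$$
\end{enumerate}
The essential point in (C) is that no embedding outside $\Sigma$ occurs in $\eta_w(y_0)$.

\begin{thm}\label{arith}
Suppose that an admissible family exists. Then either $H^1_f(K,\psi)\neq0$, or there is a nonzero $u\in\cO_K[1/v_0]^\times\otimes E$ such that $\log_p\tau(u)=0$ for all $\tau\notin\Sigma$.
\end{thm}

\subsection{The choice of a lattice}
\begin{lem}\label{lattice}
There is a $G_K$-stable submodule $L\subset V'$, equal to $V'$ away from $y_0$, such that the only irreducible quotient of $L_{y_0}$ is the trivial character.
\end{lem}

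\begin{proof}
Let $R$ be the completed local ring of $Y$ at $y_0$. The characters $1,\psi,\epsilon$ are distinct, so there is an $h\in E[G_K]$ on which they take the values $1,0,0$. By Hensel's lemma, $h$ has an eigenvector $v\in V'\otimes R$ whose eigenvalue is congruent to $1$. By absolute irreducibility, $R[G_K]v$ is a lattice. Let $L\subset V'$ be the submodule that has this completion at $y_0$ and agrees with $V'$ elsewhere.

The representations $L_{y_0}$ and $V'_{y_0}$ have the same semisimplification. The first is generated by a vector fixed by $h$, so neither $\psi$ nor $\epsilon$ is a quotient of it.
\end{proof}

The module $L$ is projective, because $\cO(Y)$ is a Dedekind domain. Let $U$ be the kernel of a surjection $L_{y_0}\to E$. It is nonzero by (A), and its constituents lie in $\{\psi,\epsilon\}$. Choose a one-dimensional quotient $\beta$ of $U$. We obtain a quotient $W$ of $L_{y_0}$ and an exact sequence
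\begin{equation}\label{ext}
0\longrightarrow\beta\longrightarrow W\longrightarrow E\longrightarrow0,\qquad \beta\in\{\psi,\epsilon\}.
\end{equation}
By the lemma, the sequence does not split. Let $c\in H^1(K,\beta)$ be its class.

\subsection{Crystalline periods}
Fix $w\mid p$. In this subsection all representations are restricted to $G_{K_w}$. The Bloch--Kato exponential is a map
$$\exp:\ \bigoplus_{\tau\in I_w}D_{\dR,\tau}(\beta)/\Fil^0\longrightarrow H^1(K_w,\beta),$$
and its image is contained in $H^1_f(K_w,\beta)$; see \cite[\S3]{BK}.

\begin{prop}\label{period}
The restriction of $c$ to $G_{K_w}$ is $\exp(z)$ for some $z$ with $z_\tau=0$ for all $\tau\notin\Sigma$.
\end{prop}

\begin{proof}
Put $\mathcal D=\Drig(L\oplus V'')\otimes\cR(\eta_w^{-1})$. By \cite[Theorems 4.4.3 and 4.4.5]{KPX}, the cohomology of $\mathcal D$ is computed by a complex of finite projective $\cO(Y)$-modules in degrees $0,1,2$, compatibly with base change. The set of $y$ with $H^0(\mathcal D_y)\ne0$ is the locus where the first differential is not injective, so it is Zariski closed. It is infinite by (C). Hence it is all of $Y$, and in particular contains $y_0$.

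Let $B_e=B_{\mathrm{cris}}^{\varphi=1}$. For any representation $N$, a map $\cR(\prod_\tau\tau^{e_\tau})\to\Drig(N)$ is the same thing as an element
$$x\in(B_e\otimes N)^{G_{K_w}}=\Dcr(N)^{\varphi=1}$$
whose $\tau$-component in $D_{\dR}(N)$ lies in $\Fil^{-e_\tau}$ for each $\tau$. Indeed, $\cR(\tau)=t_\tau\cR$, where $t_\tau$ is the factor of $t$ belonging to $\tau$ \cite[\S6.2]{KPX}. So we obtain a nonzero $x\in\Dcr(L_{y_0}\oplus V''_{y_0})^{\varphi=1}$ with
\begin{equation}\label{fil}
x_\tau\in\Fil^0\qquad\text{for all }\tau\in I_w\setminus\Sigma .
\end{equation}

The Weil--Deligne representations of $\psi$ and $\epsilon$ are $\chi_w|\cdot|_w^{1/2}$ and $|\cdot|_w$. Both are nontrivial, since $\chi_w$ is unitary. Therefore the left exact functor $\Dcr(\cdot)^{\varphi=1}$ vanishes on $\psi$ and $\epsilon$, and hence on $U$ and $V''_{y_0}$. It follows that $x$ belongs to $\Dcr(L_{y_0})$ and has nonzero image in $\Dcr(E)^{\varphi=1}=E$. After scaling and projecting to $W$, we have an invariant element $x\in B_e\otimes W$ that lifts $1$ and satisfies \eqref{fil}.

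Choose a lift $e\in W$ of $1$, and put $b=e-x\in B_e\otimes\beta$. The class $c$ is represented by the cocycle $g\mapsto(g-1)e=(g-1)b$. Thus $c=\exp(z)$, where $z$ is the image of $b$ in
$$\big((B_\dR/B_\dR^+)\otimes\beta\big)^{G_{K_w}}=D_\dR(\beta)/\Fil^0 .$$
For $\tau\notin\Sigma$, the $\tau$-components of $e$ and of $x$ both lie in $B_\dR^+\otimes W$. Hence $z_\tau=0$.
\end{proof}

\subsection{Proof of Theorem \ref{arith}}
Suppose first that $\beta=\psi$. For finite $w\nmid p$, the restriction of $\psi$ to $G_{K_w}$ is neither $1$ nor $\epsilon$, so $H^1(K_w,\psi)=0$. For $w\mid p$, Proposition \ref{period} shows that $c$ lies in $H^1_f(K_w,\psi)$. So $c$ is a nonzero element of $H^1_f(K,\psi)$.

Suppose now that $\beta=\epsilon$. By Kummer theory, $c$ is the class of a nonzero $u\in K^\times\otimes E$. If $w\nmid p$ and $\ord_w(u)\ne0$, then inertia at $w$ has infinite image on $W$. By (B), this is possible only at $v_0$.

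For $w\mid p$, the map $\exp$ is the usual exponential from $K_w\otimes E=\bigoplus_\tau E$ onto the units of $K_w$, completed and tensored with $E$. Its inverse is $(\log_p\circ\tau)_\tau$. Proposition \ref{period} therefore gives $\ord_w(u)=0$, and $\log_p\tau(u)=0$ for $\tau\in I_w\setminus\Sigma$. \qed

\section{Analytic methods}

\begin{thm}\label{anal}
If $L(\frac12,\chi)=0$, then an admissible family exists.
\end{thm}

\subsection{Holomorphic forms on $U(2,1)$}
Let $G$ be the quasi-split unitary group in three variables for $K/F$. Let $B$ be its upper triangular Borel subgroup, and $T=\{\diag(x,u,\bar x^{-1}):u\bar u=1\}$ its diagonal torus.

Let $v$ be a finite place of $F$, and let $w\mid v$ be a place of $K$. A character $\phi$ of $T(F_v)$ defines three characters $\phi_{1,w},\phi_{2,w},\phi_{3,w}$ of $K_w^\times\subset(K\otimes F_v)^\times$, whose values at $x$ are
$$\phi\big(\diag(x,1,\bar x^{-1})\big),\qquad\phi\big(\diag(1,x/\bar x,1)\big),\qquad\phi\big(\diag(\bar x^{-1},1,x)\big).$$
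If $v$ splits, these are the three coordinates of $\phi$ on the torus of $G(F_v)\simeq\GL_3(K_w)$. We call $\phi$ an \emph{exponent} of a representation of $G(F_v)$ if it occurs in the normalized Jacquet module with respect to $B$.

Each $\sigma\in\Sigma$ identifies $G(F_\sigma)$ with $U(2,1)\subset\GL_3(\C)$. Its maximal compact subgroup is $U(2)\times U(1)$. We choose the complex structure for which holomorphic vectors are killed by the root vectors of $e_3-e_1$ and $e_3-e_2$. This makes $\mathrm{Res}_{F/\Q}G$ into a Shimura datum of abelian type, and this group is quasi-split at $p$.

A \emph{weight} is a collection $a$ of integers $(a_{1,\sigma},a_{2,\sigma},a_{3,\sigma})_{\sigma\in\Sigma}$ with $a_{1,\sigma}>a_{2,\sigma}$. We extend it to all embeddings by $a_{i,\bar\sigma}=-a_{4-i,\sigma}$. A cuspidal automorphic representation is \emph{holomorphic of weight $a$} if, at each $\sigma\in\Sigma$, it is generated by a holomorphic $U(2)\times U(1)$-type of highest weight
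$$(a_{1,\sigma},\,a_{2,\sigma}+1;\ a_{3,\sigma}-1).$$
Its infinitesimal character is then $a$. If $a$ is \emph{dominant}, that is, if also $a_{2,\sigma}>a_{3,\sigma}$, then it is a holomorphic discrete series at infinity.

The weight $a$ defines the algebraic character $t\mapsto t^a=\prod_{\sigma\in\Sigma}\prod_i\sigma(t_i)^{a_{i,\sigma}}$ of $T(F\otimes\Q_p)$. Its $(i,w)$-component is $\prod_{\tau\in I_w}\tau^{a_{i,\tau}}$.

We shall use the following known facts.

\begin{prop}\label{galois}
Let $\Pi$ be cuspidal and holomorphic of weight $a$, with $a_{1,\sigma}-a_{2,\sigma}\ge2$ and $a_{2,\sigma}-a_{3,\sigma}\ge2$ for all $\sigma$.
\begin{enumerate}
\item[(i)] The base change of $\Pi$ to $\GL_3(\A_K)$ is an isobaric sum of conjugate self-dual cuspidal representations, and $\Pi$ is tempered at every place.
\item[(ii)] There is a semisimple $\rho_\Pi:G_K\to\GL_3(\overline\Q_p)$ with $\rho_\Pi^c\simeq\rho_\Pi^\vee$, which corresponds to this base change at every finite place. It is de Rham at $p$, and its $\tau$-Hodge--Tate weights are the $a_{i,\tau}$.
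\item[(iii)] If $\phi$ is an exponent of $\Pi_v$ and $w\mid v$, then the Weil--Deligne representation of $\rho_\Pi$ at $w$ has semisimplification $\phi_{1,w}\oplus\phi_{2,w}\oplus\phi_{3,w}$.
\end{enumerate}
\end{prop}

The condition on $a$ excludes the nontempered packets. Local and global base change are due to Rogawski \cite[Ch.~13]{Ro1}. The Galois representations, temperedness and local--global compatibility are in \cite{CH,Ca1,Ca2}.

\subsection{A nontempered cusp form}
Define a weight $a^0$ and a character $\phi^0$ of $T(\A_F)$ by
$$a^0_\sigma=\Big(0,\ -\frac{1+m_\sigma}2,\ \frac{1-m_\sigma}2\Big),\qquad
\phi^0\big(\diag(x,u,\bar x^{-1})\big)=\chi^{-1}(x)|x|^{-1/2}.$$
Note that $a^0_{3,\sigma}=a^0_{2,\sigma}+1$, so $a^0$ is not dominant. The components of $\phi^0$ are
\begin{equation}\label{phi0}
(\phi^0_{1,w},\phi^0_{2,w},\phi^0_{3,w})=\big(\chi_w^{-1}|\cdot|_w^{-1/2},\ 1,\ \chi_w^{-1}|\cdot|_w^{1/2}\big).
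\end{equation}

\begin{prop}\label{theta}
If $L(\frac12,\chi)=0$, then there is a cuspidal automorphic representation $\theta$ of $G$, holomorphic of weight $a^0$, such that $\phi^0_v$ is an exponent of $\theta_v$ at every finite place $v\ne v_0$.
\end{prop}

\begin{proof}
Consider Rogawski's packet with base change $\chi^{-1}|\cdot|^{1/2}\boxplus1\boxplus\chi^{-1}|\cdot|^{-1/2}$; see \cite[Chs.~12--13]{Ro1} and \cite{Ro2}. Its local packet at $v$ contains the Langlands quotient $\pi^n_v$. If $v$ is not split, it contains one more representation $\pi_v^s$. A global member with $j$ components of the second kind occurs in the discrete spectrum if and only if $(-1)^j$ is the root number of $\chi$. Such a member is cuspidal unless $j=0$ and $L(\frac12,\chi)\neq0$.

Take $\theta_v=\pi_v^n$ for all $v\neq v_0$. Take $\theta_{v_0}=\pi^n_{v_0}$ if the root number is $+1$, and $\theta_{v_0}=\pi^s_{v_0}$ otherwise. Then $\theta$ is cuspidal.

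At a finite nonsplit place, $\pi_v^n$ is the Langlands quotient of the representation induced from $\chi^{-1}(x)|x|^{1/2}$. It therefore embeds in the representation induced from $\phi_v^0$. At a split place, $\pi^n_v$ is induced from $(\chi_w^{-1}\circ\det)\boxtimes1$ on $\GL_2\times\GL_1$. By the geometric lemma, its exponents are the three shuffles of $(\chi_w^{-1}|\cdot|^{-1/2},\chi_w^{-1}|\cdot|^{1/2})$ with $(1)$. One of these is \eqref{phi0}.

At $\sigma\in\Sigma$, put $m=m_\sigma$. The representation $\pi^n_\sigma$ is a constituent of the oscillator representation of $U(2,1)$; see \cite[\S12.3]{Ro1} and \cite{GR}. In the Fock model, it is the constituent generated by the polynomials of degree $(m-1)/2$ in the two variables on which $U(2)$ acts, twisted by $\det^{-m/2}$. These polynomials form a holomorphic type, of highest weight
$$\Big(\frac m2,\frac12;-\frac12\Big)-\frac m2\,(1,1;1)=\Big(0,\frac{1-m}2;-\frac{1+m}2\Big).$$
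This is the type attached to $a^0_\sigma$.
\end{proof}

\subsection{The $p$-adic family}
Let $S$ be a finite set of finite places of $F$. We require it to contain $v_0$, the places above $p$, the places where $K/F$ or $\chi$ ramifies, and at least one further place. Let $S'$ consist of the places of $S$ that do not divide $pv_0$.

Choose a neat level $U^p=\prod_{v\nmid p} U_v$ that is hyperspecial outside $S$, with $\theta_{v_0}^{U_{v_0}}\neq0$. For $v\in S'$, take $U_v$ to have an Iwahori factorization, to be normalized by the maximal compact subgroup of $T(F_v)$, and to be small enough that $\phi_v^0$ is trivial on $U_v\cap T(F_v)$.

For $v\in S'$, the operators $[U_vtU_v]$, with $t\in T(F_v)$ contracting the unipotent radical of $B$, commute with each other. We normalize them by the square root of the modulus character. Their nowhere vanishing systems of eigenvalues on an admissible representation are then its exponents that are trivial on $U_v\cap T(F_v)$ \cite[\S4]{Cas}. Let $\mathcal H$ be the commutative algebra generated by these operators and by the spherical Hecke algebras outside $S$. The representation $\theta$ and the exponents $\phi^0_v$ define a character of $\mathcal H$.

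For an integer $n\geq0$, put $a(n)=a^0+(n,0,-n)$. Then $t^{a(n)}=t^{a^0}\,\RN_{K/\Q}(x)^n$ for $t=\diag(x,u,\bar x^{-1})$.

\begin{prop}\label{family}
There exist a closed disc $D$ around $0$, and a finite projective $\cO(D)$-module $M$ with commuting actions of $\mathcal H$ and $T(F\otimes\Q_p)$, the second one continuous, with the following properties.
\begin{enumerate}
\item[(i)] The fibre $M_0$ has an eigenvector on which $\mathcal H$ acts by the above character, and $T(F\otimes\Q_p)$ acts by $\phi^0(t)t^{a^0}$.
\item[(ii)] Let $n\in D$ be a sufficiently large integer divisible by $2(p-1)$. Every system of eigenvalues on $M_n$ comes from a cuspidal $\Pi$ that is holomorphic of weight $a(n)$. The torus $T(F\otimes\Q_p)$ acts by $\phi(t)t^{a(n)}$, for some exponent $\phi$ of $\Pi_p$.
\item[(iii)] The eigenvalues of the integral spherical Hecke operators on all fibres of $M$ are $p$-adically integral.
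\end{enumerate}
\end{prop}

\begin{proof}
We use the degree zero cuspidal case of \cite{BP}. That theory applies to any Shimura datum of abelian type whose group is quasi-split at $p$. It does not require the group to be unramified, or the ordinary locus to be nonempty.

To a character $\nu$ of the maximal compact subgroup of $T(F\otimes\Q_p)$, with values in an affinoid algebra, it attaches a complex $R\Gamma_{1,an}(U^p,\nu,cusp)^{+,fs}$. This carries actions of the torus and of the Hecke operators away from $p$. The following statements are proved in \cite{BP}.
\begin{enumerate}
\item[(a)] Locally on the base the complex has slope decompositions. The parts of bounded slope are perfect, and commute with derived base change (Theorem 6.5.2 and \S6.9).
\item[(b)] Its cohomology is concentrated in degree $0$ (\S6.7).
\item[(c)] Let $\nu$ be the product of the algebraic character $a-(1,0,-1)$ and a character of finite order. Then the corresponding part of the Jacquet module at $p$ of the classical holomorphic cusp forms of weight $a$ embeds in $H^0$ (\S4.3, Theorems 5.5.1 and 6.5.5). Here $a$ need not be dominant.
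\item[(d)] If $a$ is dominant, this embedding is an isomorphism on the small slope parts (Theorem 5.12.3 and Corollary 6.8.4).
\end{enumerate}
On a classical vector with exponent $\phi$, their normalized action of $t$ is $\phi(t)t^a$ times a fixed character with unit values. We remove that character by twisting.

Let $\nu_0$ be the weight of $(\theta,\phi^0)$, and take $\nu=\nu_0\cdot\langle\RN_{K/\Q}x\rangle^n$, with $n$ in a small disc $D$. Fix $h$ larger than the slope of $(\theta,\phi^0)$. After shrinking $D$, let $M$ be the part of $H^0$ of slope at most $h$. Apply (a) and (b) both to $\cO(D)$ and to its residue fields. This shows that $M$ is finite projective, and that its formation commutes with specialization.

Now (i) follows from (c). The differences $a_{1,\sigma}(n)-a_{2,\sigma}(n)$ and $a_{2,\sigma}(n)-a_{3,\sigma}(n)$ tend to infinity with $n$, while $h$ is fixed. So (ii) follows from (d). Finally, the Hecke correspondences away from $p$ do not increase the supremum norm on sections, which gives (iii).
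\end{proof}

Let $\mathbb T$ be the $\cO(D)$-algebra generated by the two actions on $M$. It is finite and torsion-free over $\cO(D)$, and (i) defines a point of $\operatorname{Sp}\mathbb T$. Let $Y$ be the normalization of an irreducible component through this point, and let $y_0\in Y$ lie above the point. The map $n:Y\to D$ is finite and flat, and hence open.

Let $Z\subset Y$ be the set of points above the integers in (ii). Every neighbourhood of $y_0$ contains infinitely many points of $Z$. This remains true if we enlarge $E$, pass to a finite normal cover of $Y$, shrink $Y$ to a connected affinoid neighbourhood of $y_0$, or remove finitely many points from $Z$. We do so freely. After shrinking, we have characters
$$\phi_v:T(F_v)\to\cO(Y)^\times\quad(v\in S'),\qquad\quad\omega:T(F\otimes\Q_p)\to\cO(Y)^\times .$$
At $y_0$ they specialize to $\phi_v^0$ and $\phi^0t^{a^0}$. Each $y\in Z$ comes from a cuspidal representation $\Pi_y$ to which Proposition \ref{galois} applies. Put $\rho_y=\rho_{\Pi_y}$.

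\subsection{The Galois representations}
By (iii), the spherical Hecke eigenvalues are bounded by $1$ on $Y$. They therefore form a relatively compact set of functions on any strictly smaller affinoid. Chenevier's argument \cite[Proposition 7.1.1]{Ch} then gives a continuous pseudocharacter $G_K\to\cO(Y)$ of dimension $3$, unramified outside $S$, which specializes to $\operatorname{tr}\rho_y$ for $y\in Z$. By \eqref{phi0} at the unramified places, its value at $y_0$ is $\psi^{-1}+1+\psi^{-1}\epsilon$.

After passing to a finite cover, the pseudocharacter is the trace of a direct sum of absolutely irreducible representations over the fraction field of $\cO(Y)$. Each summand contains a finitely generated stable $\cO(Y)$-lattice, on which the action is continuous; see \cite[\S7]{BC1}. Let $\rho$ be the direct sum of such lattices. Absolute irreducibility of a fibre is an open condition. So for all but finitely many $y\in Z$, the fibre of $\rho$ at $y$ is semisimple, and hence isomorphic to $\rho_y$. Put
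$$V=\rho\otimes\psi,\qquad\quad\eta_w=\psi|_{K_w^\times}\cdot\omega_{1,w}\quad(w\mid p).$$
Let $V'$ be the summand of $V$ whose fibre at $y_0$ contains the trivial character, and let $V''$ be the sum of the other summands.

\subsection{Proof of Theorem \ref{anal}}
We check the three conditions.

\medskip
(A) The semisimplification of $V_{y_0}$ is $1\oplus\psi\oplus\epsilon$. Suppose that $V'$ has rank one. Then $\rho$ has a summand $\Psi$ of rank one that specializes to $\psi^{-1}$. As $\operatorname{tr}\rho^c=\operatorname{tr}\rho^\vee$, the character $(\Psi^c)^{-1}$ is also a summand. It specializes to $\psi^c$, which is different from $\psi^{-1}$. Hence $\rho$ is a sum of three characters.

For $y\in Z$, these three characters are de Rham, so they come from algebraic Hecke characters. By the theorem of Jacquet and Shalika, those Hecke characters are the cuspidal summands of the base change of $\Pi_y$. They are conjugate self-dual by Proposition \ref{galois}(i). Thus $\Psi_y\Psi_y^c=1$ for infinitely many $y$, and so $\Psi\Psi^c=1$ on $Y$. At $y_0$ this gives $\epsilon^{-1}=1$, a contradiction.

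\medskip
(B) Only the places $w$ above some $v\in S'$ need attention. Let $\phi_{i,w}$ be the components of $\phi_v$. For $y\in Z$, the character $\phi_v(y)$ is an exponent of $\Pi_{y,v}$. By Proposition \ref{galois}(iii), the monodromy operator of $\rho_y$ at $w$ vanishes unless
\begin{equation}\label{link}
\phi_{i,w}(y)=\phi_{j,w}(y)\,|\cdot|_w\qquad\text{for some }i,j .
\end{equation}
By \eqref{phi0}, this relation holds at $y_0$ only for $(i,j)=(3,1)$. For the other pairs it therefore holds at only finitely many points of $Y$, which we discard.

Suppose that \eqref{link} holds for $(i,j)=(3,1)$ at some $y\in Z$. Take $z\in F_v^\times$ with $|z|<1$, and put $t=\diag(z,1,z^{-1})$. At $y$, the ratio $\phi_{1,w}(z)/\phi_{3,w}(z)$ equals $|z|_w^{-1}>1$. This ratio is $\phi_v(t)$ if $v$ splits, and $\phi_v(t)^2$ otherwise. So $\Pi_{y,v}$ has an exponent whose complex absolute value at $t$ is greater than $1$. By Casselman's criterion, this contradicts the temperedness of $\Pi_{y,v}$.

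Hence $\rho_y$ has no monodromy at $w$, and inertia acts on it through the characters $\phi_{i,w}(y)$. These are trivial on an open subgroup of $\cO_{K_w}^\times$ that depends only on $U_v$. The corresponding open subgroup of inertia acts trivially on infinitely many fibres of $\rho$, and therefore on $\rho$. Since $\psi$ is finitely ramified at $w$, this proves (B).

\medskip
(C) Let $w\mid p$ and $y\in Z$, and write $a=a(n(y))$. The semisimplified Weil--Deligne representation of $\rho_y$ at $w$ is the sum of the characters
$$\phi_i=\omega_{i,w}(y)\prod_{\tau\in I_w}\tau^{-a_{i,\tau}},\qquad i=1,2,3 .$$
The valuations of the units $\omega_{i,w}(p)$ are bounded on $Y$. Thus the valuations of $\phi_1(p)$, $\phi_2(p)$, $\phi_3(p)$ are, up to bounded errors, $-n(y)[K_w:\Q_p]$, $0$ and $n(y)[K_w:\Q_p]$. For $n(y)$ large, no ratio of two of the $\phi_i$ is $1$ or $|\cdot|_w$. So the Weil--Deligne representation is their direct sum.

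By Berger's correspondence \cite{Be}, the summand $\phi_1$ defines a submodule
$$\cR\Big(\phi_1\prod_\tau\tau^{b_\tau}\Big)\subset\Drig(\rho_y|_{G_{K_w}}),$$
where each $b_\tau$ is a $\tau$-Hodge--Tate weight of $\rho_y$. The largest such weight is $a_{1,\tau}$. Multiplying the submodule by $\prod_\tau t_\tau^{a_{1,\tau}-b_\tau}$ gives a submodule isomorphic to $\cR(\omega_{1,w}(y))$. After twisting by $\psi$, this is the map required in (C).

It remains to compute $\eta_w(y_0)$. By \eqref{psi} and \eqref{phi0}, the smooth parts cancel, and
$$\eta_w(y_0)=\prod_{\tau\in I_w}\tau^{e_\tau},\qquad e_\tau=\frac{1+m_\tau}2+a^0_{1,\tau}.$$
For $\sigma\in\Sigma$ we find $e_\sigma=(1+m_\sigma)/2\geq1$, and
$$e_{\bar\sigma}=\frac{1-m_\sigma}2-a^0_{3,\sigma}=0 .$$
This proves (C), and with it the theorem. \qed

\begin{rem}
The last equality is where the weight of the holomorphic form is used. If $a^0$ were replaced by its dominant rearrangement, as happens on a definite unitary group, we would get $e_{\bar\sigma}=1$. Proposition \ref{period} would then say only that $u$ is a unit at $p$.
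\end{rem}

\section{Twisted Fermat Jacobians}

\subsection{Proof of Corollary \ref{corA}}
The Jacobian of $X^r+Y^r=\delta$ is isogenous over $k$ to the product of the Jacobians of $y^r=x^a(\delta-x)$, for $1\le a\le r-2$. So we may assume that $A$ is the Jacobian of one of the listed curves of genus $g=(r-1)/2$.

Put $K=k(\mu_r)$. Its real subfield $F$ is abelian over $\Q$. The group $\mu_r$ acts on the curve, compatibly with the Galois action. Hence $V_p(A)\otimes E$ is a sum of $r-1$ eigenlines for $\mu_r$, and $\Gal(K/k)$ permutes them freely. By the theory of complex multiplication, $G_K$ acts on each line through the avatar $\psi$ of an algebraic Hecke character $\chi|\cdot|^{1/2}$, with $\chi$ unitary.

Complex conjugation exchanges the lines belonging to inverse characters of $\mu_r$, and the Weil pairing is nondegenerate on their sum. Thus $\det\Ind_K^F\psi=\epsilon$, which says that $\chi$ is self-dual. Taking one line from each orbit, we obtain
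$$L(s,A/k)=\prod_jL(s-\tfrac12,\chi_j),\qquad H^1_f(k,V_p(A)\otimes E)=\bigoplus_jH^1_f(K,\psi_j).$$
The dimension of the second space is the corank of $\Sel_{p^\infty}(A/k)$. If it is zero, then each $L(\frac12,\chi_j)$ is nonzero by the Main Theorem. \qed

\subsection{Proof of Corollary \ref{corB}}
The idea of combining a $2$-converse with Smith's theorem is taken from \cite{BT}. Let $\fr\mid r$ be a prime of $k$ at which $\delta$ is not an $r$-th power. Let $S$ be the set of places of $k$ that are infinite, divide $2r$, or occur in $\delta$. We order the quadratic characters $\xi$ by the norm of the product of the primes outside $S$ at which they ramify. A \emph{class} is the set of $\xi$ with prescribed components at all places of $S$. The classes all have the same density \cite{Wo}. Write $s(\xi)$ for the corank of $\Sel_{2^\infty}(J^\xi/k)$.

\subsubsection{The corank is almost always at most one}
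The polynomial $x^r+\delta$ is irreducible over $k_\fr$, and $k_\fr(\mu_r)/k_\fr$ is totally ramified of degree $r-1$. So its Galois group, over $k_\fr$ and over $k$, is the full affine group $\mathrm{AGL}_1(\mathbb F_r)$. The inertia group at $\fr$ is a nontrivial normal subgroup, so it contains the translations. As these have order $r$, they lie in the wild inertia group.

The module $J[2]$ is the sum zero part of the permutation module on the roots. Over $\overline{\mathbb F}_2$, it is the sum of the $r-1$ nontrivial characters of the translation subgroup, and the affine group permutes these transitively. It follows that $J[2]$ is absolutely irreducible. Since the translations have odd order and no fixed vector, we also get $H^1(\mathrm{AGL}_1(\mathbb F_r),J[2])=0$.

These facts put $J[2^\infty]$ in the alternating case of \cite[Theorem 2.14]{Sm}. Indeed:
\begin{itemize}
\item the rational Weierstrass point gives a rational symmetric theta divisor, and hence the alternating structure;
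\item by irreducibility, every twist is favored and the module is uncofavored;
\item by absolute irreducibility, $J[2]$ has no automorphism other than the identity;
\item a universal Selmer element is trivial on every procyclic subgroup, so it is inflated from $\mathrm{AGL}_1(\mathbb F_r)$, and is therefore zero.
\end{itemize}
In each class, that theorem gives the $2^j$-Selmer ranks the distribution of the kernels of successive random alternating matrices. In particular, $s(\xi)\le1$ for a set of $\xi$ of density one.

\subsubsection{The parity of the corank}
Let $\iota$ be the involution on the set of classes that multiplies $\xi_\fr$ by the unramified quadratic character. Let $\Delta=\pm r^r\delta^{r-1}$ be the discriminant of $x^r+\delta$. Note that $\ord_\fr\Delta$ is odd.

The curve and all its twists have a rational point. The formula of Kramer \cite{Kr} and Morgan \cite[Theorem 2.1]{Mo} therefore reads
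$$s(\xi)-s(1)\equiv\sum_vh_v(\xi_v)\pmod 2 .$$
Here $h_v(\xi_v)$ is the $\mathbb F_2$-dimension of the cokernel of the norm map to $J(k_v)$ from the extension cut out by $\xi_v$.

Let $v\notin S$. Then $h_v=0$ if $\xi_v$ is unramified, and $h_v=\dim J(k_v)[2]$ otherwise. The last dimension is one less than the number of cycles of Frobenius on the roots, so its parity gives the sign of that permutation. In both cases $(-1)^{h_v}=\xi_v(\Delta)$. By the product formula,
$$(-1)^{s(\xi)-s(1)}=\prod_{v\in S}(-1)^{h_v(\xi_v)}\xi_v(\Delta).$$
We have $J(k_\fr)[2]=0$ and $\fr\nmid2$. So $J(k_\fr)$ is $2$-divisible, and $h_\fr=0$ for every $\xi_\fr$. Consequently the parity of $s(\xi)$ is constant on each class, and is reversed by $\iota$.

\subsubsection{The root number}
For $v\notin S$, the local root number of $J^\xi$ is $\xi_v(-1)^g$. By the product formula again, the global root number is constant on each class. The involution $\iota$ multiplies it by $(-1)^f$, where $f$ is the conductor exponent of $J^\xi$ at $\fr$.

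Wild inertia at $\fr$ has no fixed vector on $J^\xi[2]=J[2]$. So $f$ is $r-1$ plus the Swan conductor of the permutation representation on the roots. This sum is the discriminant exponent of $k_\fr(\sqrt[r]\delta)/k_\fr$, which has the same parity as $\ord_\fr\Delta$. Hence $f$ is odd, and $\iota$ reverses the root number.

\subsubsection{Conclusion}
Exactly half of the classes have even corank, and exactly half have root number $+1$. In a class of even corank, $s(\xi)=0$ for a subset of relative density one. Each twist $J^\xi$ is the Jacobian of a curve $y^2=x^r+\delta d^r$. So Corollary \ref{corA}, with $p=2$, gives $L(1,J^\xi/k)\neq0$ on this subset.

In particular, every class of even corank has root number $+1$, and the two halves coincide. In the remaining classes the root number is $-1$, and the central value vanishes.

When $k=\Q$, the integer $|d|$ is a constant multiple of our height on each class, and $\iota$ preserves the constant. So the result also holds for the ordering by $|d|$. \qed

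\end{document}
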